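# The homotopy classification of maximally hypoelliptic differential operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to homotopy, the maximally hypoelliptic differential operators associated to an arbitrary family of Hörmander vector fields on a closed manifold. The vector bundles are held fixed, so scalar operators are included. The classes correspond bijectively to classes of $\mathbb Z/2$-equivariant matrix functions on the Helffer–Nourrigat cone. The analytic input is a noncommutative Weierstrass theorem: on a stratified group, every even singular integral operator is a norm limit of quotients of differential operators. For real analytic vector fields, we deduce a necessary and sufficient condition for the existence of an operator of nonzero index.

## 1. Introduction

In this article we ask which hypoelliptic differential operators exist, and when two of them can be deformed into one another. For elliptic operators this is Gelfand's problem [Gel], from which index theory grew.

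The groupoid calculus of van Erp and Yuncken [vEY] gives a principal symbol on every filtered manifold. Androulidakis, Mohsen and Yuncken [AMY] extended it to arbitrary Hörmander vector fields and proved that it detects maximal hypoellipticity. Mohsen [Moh] then gave an index formula, generalizing those of [vE, BvE].

These theorems concern an operator that is already given. Differential operators of nonzero index are known on contact manifolds [vE, BvE] and for some Grushin-type structures [Moh], while for many natural families the index vanishes [GK, GH]. Goffeng and Helffer [GH] point out that deformation arguments supply pseudodifferential operators in abundance, and ask for differential ones.

In the elliptic theory one passes from continuous symbols to differential operators by polynomial approximation (cf. [AB]). Here the symbols are operator valued and live on a non-Hausdorff space. We prove the required approximation theorem and use it to solve the classification problem.

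### 1.1. Outline of the strategy

Let $M$ be a closed connected $n$-manifold. Let $X_1,\dots,X_r$ be real vector fields whose brackets of length at most $s$ span $TM$. No regularity of the resulting filtration is assumed. Fix nonzero Hermitian bundles $E,F$ with connections. An operator of order $m$ has the form
$$P=\sum_{j\le m}\ \sum_{i_1,\dots,i_j}a_{i_1\dots i_j}\nabla_{X_{i_1}}\cdots\nabla_{X_{i_j}},\qquad a_{i_1\dots i_j}\in C^\infty(M;\operatorname{Hom}(E,F)).$$
We call $P$ *$H$-elliptic* if $P$ and $P^*$ are both maximally hypoelliptic of order $m$. A *homotopy* is a path of $H$-elliptic operators of a fixed order with continuously varying coefficients. To compare different orders, put $\Delta=\sum\nabla_{X_i}^*\nabla_{X_i}$. We call $P$ and $P'$ *equivalent* if $P\Delta^j$ is homotopic to $P'\Delta^{j'}$ for some $j,j'\geq0$.

Let $\mathfrak f$ be the free nilpotent Lie algebra of step $s$ on $r$ generators, again denoted $X_i$. Choose a basis $Y_1,\dots,Y_d$ of right-nested brackets, with degrees $w_1\ge\dots\ge w_d$. Each $Y_k$ is also a vector field on $M$. Define
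$$\Phi_t:T^*M\to M\times\mathfrak f^*,\qquad \Phi_t(x,\eta)=(x,\xi),\quad \xi(Y_k)=t^{w_k}\eta(Y_k(x)).$$
The *Helffer–Nourrigat cone* $\mathcal T$ is the set of limits of sequences $\Phi_{t_j}(x_j,\eta_j)$ with $t_j\downarrow0$. It is closed, and invariant under the coadjoint action and the dilations $\delta_\lambda$, $\lambda>0$ [AMY].

Differential operators see one more symmetry, the involution $\iota=\delta_{-1}$. Put
$$Z=\mathcal T\cup\iota\mathcal T,\qquad S=(Z\setminus0)/\mathbb R_+^\times .$$
Let $S_0\subseteq S$ be the subset of *characters*, meaning the points where $\xi$ vanishes on $[\mathfrak f,\mathfrak f]$.

Let $\mathbb Z/2$ act on $S$ by $\iota$, on the fibres of $E$ trivially, and on those of $F$ by $(-1)^m$. Let $V$ be its regular representation. A *formal symbol* of parity $m$ is a continuous equivariant bundle isomorphism
$$\tau:E\oplus V^N\to F\oplus V^N\quad\text{over }S,\qquad\text{with }\ \tau|_{S_0}=a\oplus1\ \text{ for some }a:E\to F .$$
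We identify $\tau$ with $\tau\oplus1_V$.

**Theorem 1.** *For each parity, there is a natural bijection between the equivalence classes of $H$-elliptic differential operators from $E$ to $F$ and the homotopy classes of formal symbols. Under it, $a$ corresponds to the principal part of the operator evaluated at the characters.*

No auxiliary bundles are added to the operators. The summand $V^N$ is absorbed by the infinite-dimensional representations.

To state the approximation theorem, let $G$ be a stratified group with complexified enveloping algebra $\mathcal U=\bigoplus\mathcal U_j$ and sub-Laplacian $L=\sum X_i^*X_i$. Let $\Sigma(G)$ be the $C^*$-algebra generated by the smooth homogeneous singular integral operators on $G$. Let $\mathcal A$ be the set of finite products of operators
$$L^k+\textstyle\sum_i T_i^*T_i,\qquad T_i\in\mathcal U_k .$$
Each such factor is a positive Rockland operator.

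**Theorem 2.** *Let $m\geq0$ and $\varepsilon>0$. Let $a_1,\dots,a_p\in\Sigma(G)$ satisfy $\iota a_i=(-1)^ma_i$. Then there are $A\in\mathcal A$, of some order $\nu$, and $D_i\in\mathcal U_{\nu+m}$ such that*
$$\|a_i-D_iA^{-1}L^{-m/2}\|<\varepsilon,\qquad i=1,\dots,p.$$

When the data are real analytic, the cycles $\Phi_t(T^*M)$ converge as $t\downarrow0$ to a Borel–Moore class $\gamma\in H_{2n}^{BM}(Z)$; see Section 7. Since $\Phi_{-t}=\iota\Phi_t$, their limit as $t\uparrow 0$ is $\iota_*\gamma$.

**Theorem 3.** *Suppose that $M$ and the $X_i$ are real analytic. There is an $H$-elliptic differential operator of nonzero index, between some pair of bundles, if and only if $\gamma+\iota_*\gamma\ne0$. If this class is nonzero on the complement of the characters, the operator can be chosen scalar.*

For example, the fields $\partial_x,\ (\sin x)^k\partial_y,\ \partial_z$ on the $3$-torus, with $k\ge1$, admit such an operator exactly when $k$ is even.

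**Remark.** The classification is stable in the order, and the proof gives no bound for the order needed to realize a class. We also treat only the case where every $X_i$ has weight one, whereas [AMY] allows arbitrary weights.

### 1.2. Structure of the paper

Section 2 recalls the symbol algebras. Theorem 2 is proved in Section 3. Theorem 1 is the composite of three bijections, constructed in Sections 4, 5 and 6. The last uses the familiar deformation of the Lie bracket to zero [vE, Ewe2, Moh]; its main lemma is an equivariant form of Mohsen's localized Connes–Thom isomorphism. Theorem 3 is proved in Section 7. Section 8 specializes to the filtered manifolds of [vEY].

## 2. Algebras of principal cosymbols

### 2.1. Cosymbols on a graded group

Let $G$ be a simply connected graded nilpotent Lie group. As in [vEY], a *cosymbol of order $m$* is a class of compactly supported distributions, modulo test functions, that is homogeneous of weight $m$. We use the following known facts.

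**(A)** [CGGP, FR] Cosymbols form a graded $*$-algebra containing $\mathcal U$. It acts on the smooth vectors of every nontrivial irreducible unitary representation $\pi$, and $\sup_\pi\|\pi(a)\|<\infty$ when $a$ has order zero. If $R\in\mathcal U_\nu$ is a positive Rockland operator, then $R^{j/\nu}$ is a cosymbol of order $j$ for every $j\in\mathbb Z$.

**(B)** [FF, Ewe1, Cre] The completion $\Sigma(G)$ of the order zero cosymbols in this norm is of type I. It acts by multipliers on the kernel $C_0^*(G)\subset C^*(G)$ of the trivial representation. Its spectrum is homeomorphic to $(\widehat G\setminus1)/\mathbb R_+^\times$.

We identify $\widehat G$ with the topological space $\mathfrak g^*/G$ by the theorem of Kirillov and Brown [Bro].

### 2.2. Restriction to closed sets

In this subsection $M$ may be any compact space. Let $\Omega\subseteq M\times\mathfrak g^*$ be closed and coadjoint invariant. We write $C^*(\Omega)$ for the image of $C(M)\otimes C^*(G)$ in the direct sum of the representations belonging to $\Omega$. The phrase "on $\Omega$" refers to this direct sum.

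If a closed invariant set $Z$ is also dilation invariant, we define $\Sigma(Z)$ in the same way from $C(M)\otimes\Sigma(G)$ and $Z\setminus0$. The irreducible representations of these quotients are exactly those used to define them.

**Lemma 4.** *Let $Y\in\mathfrak g$ have degree $w$, and suppose that $\xi([Y,\mathfrak g])=0$ throughout $Z$. Put*
$$Z'=Z\cap\{\xi(Y)=0\},\qquad\Omega=Z\cap\{\xi(Y)=\pm1\},\qquad J=\ker\big(\Sigma(Z)\to\Sigma(Z')\big).$$
*Let $R$ be a positive Rockland operator of order $\nu$, and put $b=Y^*YR^{-2w/\nu}$.*

1. *On $\Omega$ we have $b=R^{-2w/\nu}$, and $R$ is bounded below by a positive constant.*
2. *$Jb^h$ is dense in $J$ for every $h\ge1$.*
3. *Restriction to $\Omega$ is an isomorphism $J\cong C^*(\Omega)$.*

*Proof.* In the representations belonging to $Z$, the element $Y$ acts by the scalar $i\xi(Y)$. Since $b$ has order zero, it is bounded, which gives (1). The element $b\in J$ is positive and is injective in every irreducible representation of $J$. It is therefore strictly positive, which gives (2).

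The heat kernel of $R$ is integrable, so $\varphi(R)\in C_0^*(G)$ for $\varphi\in C_0(0,\infty)$. By (1), $b$ agrees on $\Omega$ with such an element. Then (2) and (B) show that $J$ restricts into $C^*(\Omega)$. The restriction is injective because every point of $Z\setminus Z'$ is a dilate of a point of $\Omega$.

Distinct orbits in $\Omega$ are not dilates of one another. So the irreducible representations of $C^*(\Omega)$ remain irreducible and inequivalent on $J$. Surjectivity follows from the Stone–Weierstrass theorem for type I algebras [Dix, 11.1.6]. $\square$

By (A) and Lemma 4(1), every cosymbol is dominated on $\Omega$ by a power of $R$.

## 3. Approximation by differential operators

Let $G$ be stratified of step $s$. Take a basis $Y_1,\dots,Y_d$ of homogeneous elements with degrees $w_1\geq\dots\geq w_d$, and put
$$Z_k=\{\xi\in\mathfrak g^*\mid\xi(Y_1)=\dots=\xi(Y_k)=0\}.$$
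Lemma 4 applies to $Z_k$ and $Y=Y_{k+1}$, with $Z'=Z_{k+1}$. Let $w$ be the degree of $Y$, let $\Omega$ be the corresponding slice, and put $c=-Y^2$. Thus $c=1$ on $\Omega$ and $c=0$ on $Z_{k+1}$.

We write the proofs for a single element. For finitely many, read it as a column vector throughout.

### 3.1. Approximation on a slice

**Proposition 5.** *Let $\mu\in\mathbb Z$ and $\varepsilon>0$. Let $\kappa\in C^*(\Omega)$ satisfy $\iota\kappa=(-1)^\mu\kappa$. Then there are a positive multiple $R$ of an element of $\mathcal A$, of some order $\nu$, an integer $l\geq0$, and $D\in\mathcal U_{\mu+l\nu}$, such that $D=0$ on $Z_{k+1}$ and*
$$\|\kappa-DR^{-l}\|<6\varepsilon\quad\text{on }\Omega.$$

*Proof.* Let $\rho$ be the direct sum of the representations belonging to $\Omega$. All norms refer to $\rho$. The homogeneous element
$$\Box=\sum_i(Y_i^*Y_i)^w\,c^{\,s-w_i}\in\mathcal U_{2ws}$$
acts in $\rho$ as the nonnegative *elliptic* element $\Box_0=\sum_i(Y_i^*Y_i)^w$. It is therefore essentially self-adjoint, and every element of $\mathcal U$ is bounded relative to one of its powers [NS]. Let $\Pi_\Lambda$ be its spectral projection for $[0,\Lambda]$.

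The element $\kappa$ is a norm limit of operators $\rho(f)$ with $f\in C_c^\infty(G)$, and $\rho(f)\Box$ is bounded. So we may fix $\Lambda>0$ with
$$\|\kappa(1-\Pi_\Lambda)\|<\varepsilon. \tag{1}$$

*Step 1: a numerator.* We claim that there is $Q\in\mathcal U$ with
$$\|(\kappa-Q)\Pi_{4\Lambda}\|<\varepsilon. \tag{2}$$
This is Harish-Chandra's argument with analytic vectors [HC]. Let $\phi$ be a norm-continuous functional that vanishes on $\mathcal U\,\Pi_{4\Lambda}$, and put $u(x)=\phi(\rho(x)\Pi_{4\Lambda})$. The function $u$ is smooth on $G$, and all its derivatives vanish at the identity. Moreover
$$|\Box_0^{\,j}u|\le\|\phi\|(4\Lambda)^j\qquad\text{for all } j.$$
By the theorem on elliptic iterates [KN], $u$ is real analytic, so $u=0$. Integrating, $\phi$ vanishes on $C^*(\Omega)\Pi_{4\Lambda}$. The Hahn–Banach theorem gives (2).

The involution $\iota$ preserves $\Omega$ and $\Box$. After averaging, we may therefore assume that $Q=\sum Q_j$ with $Q_j\in\mathcal U_j$ and $j\equiv\mu\pmod 2$.

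*Step 2: a denominator.* For an integer $p\geq1$ and $\eta>0$, put
$$T=(\Box/2\Lambda)^p,\qquad \nu=4wsp+2,\qquad R=\eta L^{\nu/2}+\sum_i(X_iT)^*(X_iT).$$
Then $\eta^{-1}R\in\mathcal A$, and
$$\nu\equiv2\pmod{2w}. \tag{3}$$
Fix a continuous $f:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We show that $f(R)$ can play the role of a spectral cut-off for $\Box$.

For a unit vector $v$ in the range of $\Pi_\Lambda$,
$$\|(1-f(R))v\|^2\le\langle Rv,v\rangle\le4^{-p}\|L\Pi_\Lambda\|+\eta\|L^{\nu/2}\Pi_\Lambda\|. \tag{4}$$
In the other direction, let $u=f(R)v$ with $v$ any unit vector. Lemma 4 gives $L\ge c_0>0$, so
$$c_0\|Tu\|^2\le\langle Ru,u\rangle\le2.$$
Choose $q$ such that $Q(1+\Box)^{-q}$ is bounded. Then
$$\|Q(1-\Pi_{4\Lambda})f(R)\|\le\sqrt{2/c_0}\;\|Q(1+\Box)^{-q}\|\,\sup_{x\ge4\Lambda}(1+x)^q(2\Lambda/x)^p. \tag{5}$$
The right side of (5) is independent of $\eta$ and tends to zero as $p\to\infty$.

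Take first $p$ large and then $\eta$ small. By (4) and (5) we can arrange that
$$\|\kappa\|\,\|\Pi_\Lambda(1-f(R))\|<\varepsilon,\qquad\|Q(1-\Pi_{4\Lambda})f(R)\|<\varepsilon.$$
Combining these with (1) and (2),
$$\|\kappa-Qf(R)\|\le\|\kappa(1-f(R))\|+\|(\kappa-Q)\Pi_{4\Lambda}\|+\|\kappa(1-\Pi_{4\Lambda})\|+\|Q(1-\Pi_{4\Lambda})f(R)\|<5\varepsilon .$$

*Step 3: restoring homogeneity.* For each $j$, choose a large integer $l_j$ with $2l_j\equiv j-\mu\pmod{2w}$. Then $Q_jR^{-l_j}$ is bounded. By (3), for every $l\in l_j+w\mathbb N$ the number
$$\alpha=(\mu+l\nu-j)/2w$$
is a positive integer. The cosymbol $Q_jc^\alpha R^{-l}$ has order $\mu$, equals $Q_jR^{-l}$ on $\Omega$, and vanishes on $Z_{k+1}$.

The spectrum of $R$ on $\Omega$ is bounded away from zero. By the classical Weierstrass theorem, $x^{l_j}f(x)$ is a uniform limit on this spectrum of polynomials in $x^{-w}$. Hence $Qf(R)$ is a norm limit of finite linear combinations of the cosymbols $Q_jc^\alpha R^{-l}$. Writing such a combination over a common denominator completes the proof. $\square$

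### 3.2. Proof of Theorem 2

Call $DA^{-1}L^{-m/2}$, with $A\in\mathcal A$ and $D\in\mathcal U_{\operatorname{ord}A+m}$, a *fraction*. We show by descending induction on $k$ that $a$ is a limit of fractions in $\Sigma(Z_k)$. For $k=d$ this algebra is zero, and $k=0$ is the theorem.

Suppose that $D_1B^{-1}$, where $B=L^{m/2}A_1$, is within $\varepsilon$ of $a$ in $\Sigma(Z_{k+1})$. By the definition of the quotient norm, there is $e\in J$ with
$$\|a-D_1B^{-1}-e\|<\varepsilon\quad\text{in }\Sigma(Z_k).$$
By averaging, we may give $e$ parity $m$. By Lemma 4(2), applied with $R=L$, we may also take $e\in Jb^h$ with $h$ as large as we wish.

Let $\mu$ be the order of $B$, so that $\mu\equiv m\pmod 2$. On $\Omega$,
$$b^hB=(L^{-wh}BL^{wh-\mu/2})\,L^{\mu/2-wh}.$$
The first factor has order zero, and the second lies in $C^*(\Omega)$ when $wh>\mu/2$. Thus $\kappa=eB$ belongs to $C^*(\Omega)$ and has parity $m$.

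Since $B^{-1}$ is bounded on $\Omega$, Proposition 5 provides $D,R,l$ with $\|e-DR^{-l}B^{-1}\|<\varepsilon$ on $\Omega$. Both terms have order zero and vanish on $Z_{k+1}$, so the same bound holds in $\Sigma(Z_k)$. Finally,
$$D_1B^{-1}+DR^{-l}B^{-1}=(D_1R^l+D)\,(A_1R^l)^{-1}L^{-m/2}$$
is a fraction, and it is within $2\varepsilon$ of $a$. $\square$

## 4. Differential operators and invertible cosymbols

We return to the setting of Section 1.1. The terms of order $m$ in $P$ define a family $P_x\in\operatorname{Hom}(E_x,F_x)\otimes\mathcal U_m(\mathfrak f)$. Put
$$\sigma(P)=(P_xL^{-m/2})_{x\in M}\ \in\ \operatorname{Hom}(E,F)\otimes_{C(M)}\Sigma(Z).$$

The main theorem of [AMY] says that $P$ is maximally hypoelliptic if and only if $P_x$ is injective on smooth vectors at all nonzero points of $\mathcal T$. In that case $P_xL^{-m/2}$ is bounded below in these representations; see [HN] and [AMY, §3]. Since $\iota P_x=(-1)^mP_x$, we may replace $\mathcal T$ by $Z$. Hence

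$$P\text{ is $H$-elliptic}\iff\sigma(P)\text{ is invertible}.$$

Let $\mathcal X_0$ be the space of invertible elements $\sigma$ with $\iota\sigma=(-1)^m\sigma$.

**Proposition 6.** *The map $P\mapsto\sigma(P)$ induces a bijection from equivalence classes of $H$-elliptic operators of parity $m$ onto $\pi_0(\mathcal X_0)$.*

*Proof.* The map is well defined because $\sigma(P\Delta)=\sigma(P)$.

Any element of parity $m$ is a limit of finite sums $\sum\varphi_i\otimes a_i$, where the $\varphi_i$ are smooth sections of $\operatorname{Hom}(E,F)$ and the $a_i$ are cosymbols of parity $m$ on the free group. By Theorem 2 it is a limit of fractions $D_xA^{-1}L^{-m/2}$, where $D_x$ is smooth in $x$ and $A\in\mathcal A$ is constant. Using a partition of unity in the parameter, a path can be approximated in the same way with a single $A$.

If $\sigma\in\mathcal X_0$, a sufficiently close fraction lies in the same component. Each factor of $A$ can be deformed linearly to a power of $L$ through positive Rockland operators. This joins the fraction to $\sigma(P)$, where $P$ is any operator with $P_x=D_x$. So the map is surjective.

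Now let $\sigma(P_0)$ and $\sigma(P_1)$ be joined by a path in $\mathcal X_0$. After multiplying by powers of $\Delta$, both operators have the same order $m$. Approximate the path by $D_tA^{-1}L^{-m/2}$, and realize $D_t$ and $A$ as differential operators on $M$. If the approximation is close enough, each $D_t$ is $H$-elliptic, and so is the segment from $P_iA$ to $D_i$ for $i=0,1$. Since $P_iA$ is homotopic to $P_i\Delta^{\operatorname{ord}A/2}$, the operators $P_0$ and $P_1$ are equivalent. $\square$

## 5. Absorbing the auxiliary bundles

Let $\mathcal B$ be a unital $C(M)$-algebra with a $\mathbb Z/2$-action and an equivariant surjection onto $C(S_0)$ with kernel $I$. Write $\mathcal X_N(\mathcal B)$ for the space of equivariant isomorphisms
$$(E\oplus V^N)\otimes\mathcal B\to(F\oplus V^N)\otimes\mathcal B$$
that have the form $a\oplus1$ modulo $I$. Let $\pi_0\mathcal X_\infty(\mathcal B)$ be the direct limit of their sets of components. Then $\mathcal X_0(\Sigma(Z))$ is the space $\mathcal X_0$ above, and $\pi_0\mathcal X_\infty(C(S))$ is the set of homotopy classes of formal symbols.

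**Proposition 7.** *For every $N$, the inclusion $\mathcal X_0(\Sigma(Z))\to\mathcal X_N(\Sigma(Z))$ is a weak homotopy equivalence.*

We use the filtration of Section 3. Let $Y_1,\dots,Y_{d'}$ be the basis elements of degree at least two. Put
$$\mathcal B_k=\Sigma\big(Z\cap(M\times Z_k)\big),$$
so that $\mathcal B_0=\Sigma(Z)$ and $\mathcal B_{d'}=C(S_0)$. For $k<d'$, let $J_k$ be the kernel of $\mathcal B_k\to\mathcal B_{k+1}$. By Lemma 4, $J_k\cong C^*(\Omega_k)$ for the corresponding slice $\Omega_k$.

**Lemma 8.** *The multiplier algebra of $J_k$ contains a sequence of isometries $\Theta_\alpha$ with orthogonal ranges, infinitely many even and infinitely many odd, such that $\Theta_\alpha^*j\to0$ for all $j\in J_k$.*

*Proof.* Write $Y=Y_{k+1}=[X,W]$, where $X$ is a generator and $W$ has degree $w_{k+1}-1$. Elements of degree greater than $w_{k+1}$ vanish on $\Omega_k$. So $X,W,Y$ generate a representation of the Heisenberg group with central characters $\pm1$.

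By the Stone–von Neumann theorem, we obtain a nondegenerate equivariant homomorphism from $\mathcal K(L^2\mathbb R)\oplus\mathcal K(L^2\mathbb R)$ to the multipliers of $J_k$. If $w_{k+1}$ is odd, $\iota$ exchanges the two summands. If $w_{k+1}$ is even, then $X$ and $W$ are both odd, and $\iota$ acts on each summand by conjugation with the parity operator, whose two eigenspaces are infinite-dimensional.

In either case $\mathcal L(L^2\mathbb R)\oplus\mathcal L(L^2\mathbb R)$ contains isometries with orthogonal ranges, infinitely many of each parity. Their adjoints tend to zero on compact operators, and their images are the required multipliers. $\square$

Let $q:V^N\to F\oplus V^N$ be the inclusion. Let $\mathcal S_k$ be the space of left-invertible equivariant maps
$$v:V^N\otimes\mathcal B_k\to(F\oplus V^N)\otimes\mathcal B_k$$
that equal $q$ over $C(S_0)$.

If $v'$ is close to $v$, then $v'=gv$ with
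$$g=1+(v'-v)(v^*v)^{-1}v^*. \tag{6}$$
This element is equivariant, close to $1$, and equal to $1$ over $C(S_0)$. So any homotopy of a compact family in $\mathcal S_k$ is implemented by a finite product of families of such elements.

**Lemma 9.** *Each $\mathcal S_k$ is weakly contractible.*

*Proof.* The space $\mathcal S_{d'}$ is a point, and we argue by descending induction. Take a compact family $v$ in $\mathcal S_k$. Its image in $\mathcal S_{k+1}$ can be deformed to $q$. The factors (6) that implement this deformation lift to invertible elements over $\mathcal B_k$. We may therefore assume that $v-q$ has coefficients in $J_k$.

Choose sections $f_1,\dots,f_h$ of $F$ with $\sum|f_i|^2=1$, and an orthonormal basis $e_\beta$ of $V^N$ consisting of eigenvectors of $\iota$. Define an isometry $\Theta:V^N\otimes J_k\to F\otimes J_k$ by
$$\Theta(e_\beta\otimes j)=\sum_if_i\otimes\Theta_{\alpha(\beta,i)}\,j.$$
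Here the indices $\alpha(\beta,i)$ are distinct, and the parities are chosen to make $\Theta$ equivariant. By taking the indices large, we make $\Theta^*(v-q)$ uniformly small. Note also that $\Theta^*q=0$.

Let $e$ be an element of an invariant approximate unit of $J_k$, with $0\le e\le1$. Put $t=\Theta e$ and $v_\theta=q+\theta(v-q)$. We deform $v$ along the three segments
$$v\ \longrightarrow\ v+t\ \longrightarrow\ q+t\ \longrightarrow\ q.$$
Since $t^*v$ is small and $t^*q=0$, the first and third segments consist of left-invertible maps.

On the second segment, $(v_\theta+t)^*(v_\theta+t)$ is close to $v_\theta^*v_\theta+e^2$. Write $v_\theta^*v_\theta=1+j_\theta$. The $j_\theta$ range over a compact set of matrices over $J_k$ and satisfy $j_\theta\ge-1$. If $e$ is far enough along the approximate unit, then $j_\theta$ is close to $ej_\theta e\ge-e^2$. Thus $(v_\theta+t)^*(v_\theta+t)\ge\frac12$, and the deformation stays in $\mathcal S_k$. $\square$

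*Proof of Proposition 7.* Restriction to the summand $V^N$ maps $\mathcal X_N(\Sigma(Z))$ to $\mathcal S_0$. By (6) this is a Serre fibration, and by Lemma 9 its base is weakly contractible. The fibre over $q$ consists of the invertible matrices $\left(\begin{smallmatrix}\sigma&0\\ z&1\end{smallmatrix}\right)$ with $z$ vanishing over $S_0$. Scaling $z$ to zero retracts this fibre onto $\mathcal X_0$. $\square$

## 6. Deformation to commutative symbols

### 6.1. The deformation

Let $\mathfrak h$ be a nilpotent Lie algebra with an involutive automorphism $\iota$. For $\hbar\in[0,1]$, let $\mathfrak h_\hbar$ have the bracket $\hbar[\,\cdot\,,\cdot\,]$. All these algebras are quotients, by maps $p_\hbar$, of a single free nilpotent Lie algebra $\mathfrak g$ on the vector space $\mathfrak h$. For a closed invariant set $\Omega\subseteq M\times\mathfrak h^*$, put
$$\overline\Omega=\{(x,\hbar,\xi\circ p_\hbar)\mid(x,\xi)\in\Omega,\ \hbar\in[0,1]\}\subseteq M\times[0,1]\times\mathfrak g^*.$$
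This set is closed and coadjoint invariant. So $C^*(\overline\Omega)$ is a $C[0,1]$-algebra, with fibres $C_0(\Omega)$ at $0$ and $C^*(\Omega)$ at $1$. It is also a quotient of the $C^*$-algebra of the corresponding bundle of groups, which is the description used in [Moh].

Call a $C[0,1]$-algebra with a fibrewise $\mathbb Z/2$-action *$K$-constant* if every evaluation map induces isomorphisms on $K_*$ and $K_*^{\mathbb Z/2}$. This property has three permanence features.

- It passes to extensions, by the five lemma.
- It passes to tensor products with $C_0(\mathbb R)$, where $\iota$ acts on $\mathbb R$ by either sign. For the sign $-1$, decompose $\mathbb R$ into $\{0\}$ and its complement.
- It passes to crossed products by fibrewise actions of $\mathbb R$ that $\iota$ normalizes by a sign. This follows from the natural Connes–Thom isomorphism $K_*^{\mathbb Z/2}(\mathcal B\rtimes\mathbb R)\cong K_*^{\mathbb Z/2}(\mathcal B\otimes C_0(\mathbb R))$ and its nonequivariant version [Con, Kas].

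**Lemma 10.** *If $\Omega$ is $\iota$-invariant, then $C^*(\overline\Omega)$ is $K$-constant.*

*Proof.* Suppose that $g:\Omega\to[0,1]$ is continuous and invariant under both the coadjoint action and $\iota$. We claim that the lemma for all level sets of $g$ implies the lemma for $\Omega$.

Indeed, $g$ makes the kernel of an evaluation map, and also its crossed product by $\mathbb Z/2$, into an algebra over an interval whose fibres have zero $K$-theory. By Mayer–Vietoris, a nonzero $K$-theory class would remain nonzero on one half of the interval, and hence on a nested sequence of intervals shrinking to a point. This contradicts the continuity of $K$-theory.

Applying the claim to functions on $M$, we may assume that $M$ is a point. If there is a counterexample, choose one whose Zariski closure is minimal, and let $O$ be an orbit in it. Coadjoint orbits are real algebraic sets [CG, §3.1]. So if $\Omega\neq O\cup\iota O$, the polynomial functions on $\Omega$ that vanish on $O\cup\iota O$ form a nonzero, locally nilpotent $\mathfrak h$-module. By Engel's theorem it contains a nonzero invariant $f$. The function $f^2+(\iota f)^2$ is invariant and nonconstant, and its level sets have smaller Zariski closures. This contradicts the claim and minimality.

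It remains to treat $\Omega=O\cup\iota O$. If $\iota O\ne O$, the algebra is a sum of two copies exchanged by $\iota$, and we are reduced to the case of trivial $\iota$. So assume that $\iota O=O$, and use induction on $\dim\mathfrak h$. We may divide by the largest ideal on which $O$ vanishes, which is $\iota$-stable. If then $\dim\mathfrak h\le1$, the algebra is $C[0,1]$.

Otherwise we are in the situation of Kirillov's lemma [CG, §1.1]. The centre is spanned by an element $Y$ equal to $1$ on $O$, and necessarily $\iota Y=Y$. Choose a noncentral $\iota$-eigenvector $W$ in the second centre. Its centralizer $\mathfrak n$ is an $\iota$-stable ideal of codimension one. Choose an $\iota$-eigenvector $X$ with $[X,W]=Y$.

The orbit $O$ is the full preimage of its restriction $O'\subseteq\mathfrak n^*$. The set $O_0=O'\cap\{\xi(W)=0\}$ is a single $\iota$-stable orbit of $\mathfrak n$. The maps $\exp(t\operatorname{ad}X)$ are automorphisms of every $\mathfrak n_\hbar$, and they translate the central element $W$. Hence, equivariantly,
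$$C^*(\overline{O'})\cong C_0(\mathbb R)\otimes C^*(\overline{O_0}),\qquad C^*(\overline O)\cong C^*(\overline{O'})\rtimes\mathbb R,$$
where in the crossed product $t$ acts on the fibre at $\hbar$ by $\exp(\hbar t\operatorname{ad}X)$. The inductive hypothesis and the permanence properties finish the proof. $\square$

### 6.2. Proof of Theorem 1

Take $\mathfrak h=\mathfrak f$. Then $\mathfrak g$ inherits a grading, and we can form $\Sigma(\overline Z)$. Its fibres are $C(S)$ at $\hbar=0$ and $\Sigma(Z)$ at $\hbar=1$. To see this, push cosymbols forward along $p_\hbar$ and use (B) with the Stone–Weierstrass theorem.

Restriction to the characters maps $\Sigma(\overline Z)$ onto $C(S_0\times[0,1])$. Let $\overline I$ be the kernel. By Lemma 4, $\overline I$ has a finite filtration with subquotients $C^*(\overline{\Omega_k})$. By Lemma 10, it is $K$-constant.

Let $\mathcal B\subseteq\Sigma(\overline Z)$ consist of the elements whose restriction to the characters is independent of $\hbar$. The two evaluation maps
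$$C(S)\longleftarrow\mathcal B\longrightarrow\Sigma(Z)$$
are surjective and compatible with the quotient $C(S_0)$. The kernel $\mathcal N$ of either one is the kernel of an evaluation map of $\overline I$, so $K_*^{\mathbb Z/2}(\mathcal N)=0$.

Each map therefore induces a bijection on $\pi_0\mathcal X_\infty$. For surjectivity, the obstruction to lifting an equivariant isomorphism, after adding copies of $V$, is its index in $K_0^{\mathbb Z/2}(\mathcal N)=0$. Any lift has the required form over $S_0$. For injectivity, paths lift, and two lifts of the same element differ by an automorphism congruent to $1$ modulo $\mathcal N$. After adding copies of $V$, such an automorphism is null-homotopic because $K_1^{\mathbb Z/2}(\mathcal N)=0$.

Together with Propositions 6 and 7, this gives bijections
$$\{\text{classes of operators}\}\cong\pi_0\mathcal X_0\cong\pi_0\mathcal X_\infty(\Sigma(Z))\cong\pi_0\mathcal X_\infty(\mathcal B)\cong\pi_0\mathcal X_\infty(C(S)).$$
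Each of them respects restriction to $S_0$. $\square$

## 7. The index

### 7.1. The index of a formal symbol

Forgetting the involution, a formal symbol $\tau$ defines a difference class $[\tau]\in K^0(Z)$. Let $\mathcal W\subseteq M\times\mathfrak f^*\times[0,1]$ be the closure of the union of the sets $\Phi_t(T^*M)\times\{t\}$, for $0<t\le1$. Thus
$$\mathcal W=\mathcal T\times\{0\}\ \sqcup\ T^*M\times(0,1].$$
Extending a class from $t=0$ and restricting it to $t=1$ defines a map $\operatorname{Ex}:K^0(\mathcal T)\to K^0(T^*M)$.

**Proposition 11.** *If $P$ corresponds to $\tau$ under Theorem 1, then $\operatorname{ind}P$ is the Atiyah–Singer index of $\operatorname{Ex}([\tau]|_{\mathcal T})$.*

*Proof.* Mohsen's theorem [Moh, Theorem A] states that $\operatorname{ind}P$ is the Atiyah–Singer index of $\operatorname{Ex}(\mu^{-1}[\sigma(P)])$. Here $[\sigma(P)]\in K_0(C^*(\mathcal T))$ is the class of the symbol as a Fredholm multiplier. The isomorphism $\mu:K^0(\mathcal T)\to K_0(C^*(\mathcal T))$ is given by the two evaluations of $C^*(\overline{\mathcal T})$.

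A distribution representing an order zero cosymbol is a multiplier of $C^*(G)$. In each representation it differs from the cosymbol by an operator whose product with a fixed positive Rockland operator is uniformly bounded. So for every closed conic invariant set $Z'$ we get a homomorphism from $\Sigma(Z')$ to the multipliers of $C^*(Z')$ modulo $C^*(Z')$, compatible with restriction.

By Section 6.2, there is an invertible element over $\Sigma(\overline Z)$ that restricts to $\tau$ at $\hbar=0$ and to $\sigma(P)\oplus1$ at $\hbar=1$, up to stabilization and homotopy. Its class in $K_0(C^*(\overline{\mathcal T}))$ shows that $\mu([\tau]|_{\mathcal T})=[\sigma(P)]$. $\square$

### 7.2. Proof of Theorem 3

For analytic data, the sets $\mathcal W$, $Z$ and $S$ are globally subanalytic [DM]. The set $\mathcal T$ lies in the frontier of a set of dimension $2n+1$, so $\dim Z\le2n$.

The Borel–Moore boundary of the oriented manifold $T^*M\times(0,1)$ in $\mathcal W$ is the difference of the fundamental class of $T^*M$ and a class on $\mathcal T$. The image of the latter in $H^{BM}_{2n}(Z)$ is, by definition, $\gamma$. Proposition 11 and the Atiyah–Singer formula give
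$$\operatorname{ind}P=\pm\big\langle\operatorname{ch}[\tau]\operatorname{Td}(TM\otimes\mathbb C),\gamma\big\rangle,$$
with a sign depending only on $n$. Equivariance of $\tau$ implies $\iota^*[\tau]=[\tau]$, and the Todd class is pulled back from $M$. Hence
$$2\operatorname{ind}P=\pm\big\langle\operatorname{ch}[\tau]\operatorname{Td}(TM\otimes\mathbb C),\gamma+\iota_*\gamma\big\rangle.$$
So every index vanishes if $\gamma+\iota_*\gamma=0$.

Conversely, suppose that this class is nonzero. A class of top degree is determined by its multiplicities on the regular part. So there is an open subset $U\subseteq S$, homeomorphic to $\mathbb R^{2n-1}$, such that $\gamma+\iota_*\gamma$ has a constant multiplicity $j\ne0$ on $U\times\mathbb R_+^\times$.

The fixed set of $\iota$ has empty interior in $S$. Indeed, a fixed point $\xi$ vanishes on the generators, so $\xi([X,W])\ne0$ for some generator $X$ and some $W$. The coadjoint flow of $W$ immediately moves $\xi$ off the fixed set. We may therefore shrink $U$ so that $U\cap\iota U=\emptyset$.

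Choose $u:S\to GL_N(\mathbb C)$ that equals $1$ outside $U$ and represents a generator of $K^1(U)$. Then $\tau=u\cdot(u\circ\iota)$ is an even formal symbol with $E=F=\mathbb C^N$. Theorem 1 provides a corresponding differential operator, and its index is $\pm j\neq0$.

If the class is nonzero away from the characters, we can take $U$ disjoint from $S_0$. Let $\tau$ act on the invariant part of $V^N$, and extend it by the identity to $\mathbb C\oplus V^N$. This is a formal symbol with $E=F=\mathbb C$ and the same difference class. Theorem 1 now provides a scalar operator. $\square$

**Example 12.** Take $\partial_x,\ (\sin x)^k\partial_y,\ \partial_z$ on the $3$-torus, with covariables $\xi,\eta,\zeta$. We compare the limits $t\downarrow0$ and $t\uparrow0$.

Where $\sin x\ne0$, the map $\Phi_t$ extends through $t=0$ in the coordinates $(x,y,z,t\xi,t\eta,t\zeta)$. Their Jacobian is $t^3$, so $\iota_*\gamma=-\gamma$ there.

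Over $x=0$, the characters form a set of dimension five, which carries no part of $\gamma$. The remaining points of the cone are parametrized by
$$(x/t,\ y,\ z,\ t\xi,\ t^{k+1}\eta,\ t\zeta),\qquad t^{k+1}\eta\ne0,$$
and in these coordinates $\Phi_t$ again extends through $t=0$. The Jacobian is $t^{k+2}$, so $\iota_*\gamma=(-1)^k\gamma\neq0$ on this piece. The same holds over $x=\pi$.

For odd $k$, every $H$-elliptic differential operator therefore has index zero. For even $k$, there are scalar ones of nonzero index.

## 8. Filtered manifolds

Suppose now that, for each $j$, the brackets of length at most $j$ span a subbundle of $TM$. Let $H$ be the span of the $X_i$, and assume that $H\neq TM$. This is a filtered manifold in the sense of [vEY], and $H$-ellipticity has its usual meaning. No analyticity is needed here.

In this case $Z=\mathfrak t_H^*M\cong T^*M$, and $\operatorname{Ex}$ is the identity. The space $S$ is the cosphere bundle, and $S_0$ is the sphere bundle of $H^*$. The involution acts by $-1$ on the odd layers. Their total rank $d_-$ has the same parity as the homogeneous dimension $d_H$.

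**Corollary 13.**

1. *There are no $H$-elliptic differential operators of odd order.*
2. *If $\operatorname{rank}H\ge3$, the equivalence classes of scalar $H$-elliptic differential operators are in bijection with*
$$H^1(M;\mathbb Z)\times K^1_{\mathbb Z/2}(S\setminus S_0).$$
3. *The set of indices of scalar $H$-elliptic differential operators is $\mathbb Z$ if $d_H$ is even, and $\{0\}$ if $d_H$ is odd.*

*Proof.* A nonzero covector supported in the second layer defines a fixed point $z\in S\setminus S_0$. At $z$, an odd formal symbol would be an isomorphism between two representations of $\mathbb Z/2$ with different characters. This proves (1).

For (2), scalar even formal symbols form a group. The map $\tau\mapsto a$ is a fibration over the space of maps from the projective bundle of $H^*$ to $\mathbb C^\times$. The fibres of that bundle are connected and have $H^1(\,\cdot\,;\mathbb Z)=0$. So this space of maps is weakly equivalent to $C(M,\mathbb C^\times)$, whose components form $H^1(M;\mathbb Z)$. Nonvanishing functions on $M$ are themselves formal symbols, so the fibration splits. The components of the fibre over $1$ form $K^1_{\mathbb Z/2}(S\setminus S_0)$.

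For (3), suppose first that $d_H$ is odd. Then $\iota$ reverses the orientation of $T^*M$ and fixes $[\tau]$, so the index vanishes by Proposition 11. This vanishing was proved by Dave and Haller [DH] using the heat kernel.

If $d_H$ is even, then $z$ has an invariant neighbourhood
$$U\cong\mathbb R^{2n-1-d_-}\times\mathbb C^{d_-/2}$$
disjoint from $S_0$, on which $\iota$ acts by $-1$ on the second factor. By equivariant Bott periodicity, the forgetful map $K^1_{\mathbb Z/2}(U)\to K^1(U)\cong\mathbb Z$ is onto. Each element of $K^1_{\mathbb Z/2}(U)$ is represented by a scalar formal symbol, and a generator of $K^1(U)$ has index $\pm1$. Theorem 1 and Proposition 11 complete the proof. $\square$

For instance, on a cooriented contact manifold of dimension at least five, $S\setminus S_0$ consists of two copies of the complex vector bundle $H^*$. By the Thom isomorphism, the scalar operators are classified by $H^1(M;\mathbb Z)\times K^1(M)^4$.
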